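\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Hol}{\mathrm{Hol}}

\begin{document}
\title{Stretch factors in normal subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every infinite normal subgroup of the mapping class group of genus $g\ge2$ contains pseudo-Anosov elements of all trace field degrees $1\le d\le 3g-3$. If $g$ is large in terms of the degree, such a subgroup also realises a power of any given bi-Perron unit as a stretch factor. Both results have versions in each component of a stratum that the subgroup meets.
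\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be an oriented surface of genus $g$ with $s$ punctures and of complexity $\xi=3g-3+s\ge1$. A pseudo-Anosov element $f$ of the mapping class group $\Mod(\Sigma)$ acts affinely on a quadratic differential, and expands one of its foliations by the stretch factor $\lambda(f)>1$. The \emph{trace field} of $f$ is $\Q(\lambda+\lambda^{-1})$. This paper asks how much of the arithmetic of stretch factors is lost when $f$ is required to lie in a given normal subgroup.

\subsection*{The arithmetic of stretch factors}
The degree of a stretch factor is at most $2\xi$ by Thurston~\cite{Th}, and Strenner~\cite{St1} determined which degrees occur on closed surfaces. Fried~\cite{Fr} showed that a stretch factor is a \emph{bi-Perron unit}: an algebraic unit $\lambda>1$ whose conjugates, apart from $\lambda$ and possibly $\lambda^{-1}$, lie in the annulus $\lambda^{-1}<|z|<\lambda$. He asked whether every bi-Perron unit has a power that is a stretch factor. Pankau~\cite{Pa} proved this for Salem numbers, Liechti and Pankau~\cite{LP} for units whose conjugates are real or unimodular, and Kenyon~\cite{Ke} treated cubic Pisot units. In these results the surface is chosen to suit $\lambda$, and the whole mapping class group is available.

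\subsection*{Normal subgroups}
Lanneau and Liechti~\cite{LL1} realised all trace field degrees $1\le d\le g$ in every component of every stratum of Abelian differentials. In that paper they record a question of Margalit, who asks for the degrees attained in the Torelli group and in other normal subgroups of infinite index. They later realised all trace field degrees $1\le d\le 3g-3$ in the Torelli group~\cite{LL2}, using the Thurston--Veech construction~\cite{Th,Ve2}.

Every infinite normal subgroup contains pseudo-Anosov elements~\cite{Lo,Iv}. However, unlike the Torelli group, it need not contain any multitwist, and it can even be free and purely pseudo-Anosov~\cite{DGO}. So one cannot start from an explicit configuration of curves.

\subsection*{Main results}
We answer Margalit's question for trace field degrees and for even stretch factor degrees in all infinite normal subgroups. We also show that Fried's question has a positive answer inside each of them, with a bound on the complexity that does not depend on the subgroup.

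\begin{thm}\label{thm:main}
Let $N$ be an infinite normal subgroup of $\Mod(\Sigma)$.
\begin{enumerate}
\item For every $1\le d\le\xi$, the group $N$ contains a pseudo-Anosov element with trace field of degree $d$ and stretch factor of degree $2d$.
\item Let $\lambda$ be a bi-Perron unit such that $\lambda+\lambda^{-1}$ has degree $d$. If $\xi\ge3(d+1)(6d+7)$, then a power of $\lambda$ is the stretch factor of an element of $N$.
\end{enumerate}
\end{thm}

This applies, for example, to every term of the Johnson filtration, to the normal closure of any power of a pseudo-Anosov class, and to point-pushing subgroups.

We prove more precise statements, which also prescribe the stratum. Let $\cC$ be a connected component of a stratum of quadratic differentials on $\Sigma$, where squares of Abelian differentials are allowed. Its \emph{rank} is $n=g$ in the Abelian case. Otherwise it is $n=g-1+m/2$, where $m$ is the number of singularities of odd order. We say that a pseudo-Anosov class \emph{belongs to $\cC$} if its differential does. Its trace field then has degree at most $n$. A subgroup \emph{meets} $\cC$ if one of its elements belongs to $\cC$.

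\begin{thm}\label{thm:degree}
Let $N$ be a normal subgroup that meets a component $\cC$ of rank $n$, and let $1\le d\le n$. Then $N$ contains elements belonging to $\cC$ whose stretch factor $\lambda$ has degree $2d$ and for which $\theta=\lambda+\lambda^{-1}$ has degree $d$. Moreover, the other $d-1$ conjugates of $\theta$ can be placed arbitrarily close to the roots of any given real polynomial of degree $d-1$.
\end{thm}

\begin{thm}\label{thm:fried}
Let $N$ be a normal subgroup that meets a component $\cC$ of rank $n$. Let $\lambda$ be a bi-Perron unit such that $\lambda+\lambda^{-1}$ has degree $d$, and assume $n\ge3(d+1)(6d+7)$. Then for all sufficiently divisible $k\ge1$, the number $\lambda^k$ is the stretch factor of an element of $N$ belonging to $\cC$.
\end{thm}

For $N=\Mod(\Sigma)$, Theorem~\ref{thm:degree} recovers the degrees found in~\cite{LL1}, although our examples are not products of two affine multitwists. In general they cannot be, since such products have totally real trace fields~\cite{HL}. The last assertion of Theorem~\ref{thm:degree} strengthens Strenner's theorem that conjugates of stretch factors are dense in the plane~\cite{St2}.

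\begin{proof}[Proof of Theorem~\ref{thm:main}]
The principal stratum has rank $\xi$, so it suffices to show that $N$ meets it. Let $F^+,F^-$ be the foliations of a principal differential. The group $N$ contains a pseudo-Anosov class~\cite{Iv}, and $\Mod(\Sigma)$ acts minimally on projective measured foliations. Hence there are independent pseudo-Anosov classes $a,b\in N$ such that the attracting point of $a$ is close to $F^+$ and the repelling point of $b$ is close to $F^-$. For large $k$, the class $a^kb^k$ is pseudo-Anosov with fixed points close to $F^\pm$. A differential depends continuously on its pair of foliations~\cite{GM}, and the principal stratum is open.
\end{proof}

\begin{cor}\label{cor:fields}
Let $N$ be an infinite normal subgroup of $\Mod(\Sigma)$.
\begin{enumerate}
\item The stretch factors of $N$ include Salem numbers of every even degree from $4$ to $2\xi$. Its trace fields have all signatures $(r_1,r_2)$ with $r_1\ge1$ and $r_1+2r_2\le\xi$.
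\item Let $K\subset\R$ be a number field of degree $d$ with $3(d+1)(6d+7)\le\xi$. Then $K$ is the trace field of some $f\in N$. If $d\ge3$, one can arrange $\Q(\lambda(f))=K$. In particular, all odd stretch factor degrees $d\ge3$ in this range occur in $N$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Theorem~\ref{thm:degree} to the principal stratum and to a polynomial with simple roots, chosen in $(-2,2)$ in the Salem case. For (2), let $d\ge3$. Dirichlet's theorem gives a unit $\lambda>1$ of $K$ with $\log|\sigma(\lambda)|/\log\lambda$ close to $-1/(d-1)$ for all other embeddings $\sigma$. It is bi-Perron, and for large $k$ both $\lambda^k$ and $\lambda^k+\lambda^{-k}$ generate $K$. If $d\le2$, let $\lambda+\lambda^{-1}$ be a large Pisot number generating $K$. Now apply Theorem~\ref{thm:fried}.
\end{proof}

For comparison, Shin~\cite{Sh} constructed Salem stretch factors of degree $2g$ in the full mapping class group. One part of Margalit's question is not settled here.

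\begin{que}
Does every infinite normal subgroup contain stretch factors of every odd degree $3\le d\le\xi$? Corollary~\ref{cor:fields} only reaches odd degrees of order $\sqrt\xi$.
\end{que}

\subsection*{Outline of the proof of the main results}
There are four steps.
\smallskip

\emph{Step 1) linearise.} Near a Teichm\"uller disc, a multitwist whose exponents all have the same sign acts linearly on measured foliations. This gives a criterion in the spirit of the constructions of Thurston--Veech and Penner~\cite{Pe}, see \S\ref{sec:criterion}.
\smallskip

\emph{Step 2) enter the normal subgroup.} In \S\ref{sec:pair} we find two multicurves $\beta,\gamma$ in general position that differ by an element of $N$. Their twists commute modulo $N$, so every word with vanishing exponent sums lies in $N$.
\smallskip

\emph{Step 3) hide the signs.} Let $b$ be a component of $\beta$ and let $\delta$ be any integer vector. For large $D>0$, each factor of $T_\gamma^{D}T_b^mT_\gamma^{\delta-D}$ has exponents of one sign. The product differs from $T_\gamma^\delta$ by a twist along a single curve. So arbitrary exponents become available at the cost of a perturbation of rank one. In \S\ref{sec:degree} we let $m$ tend to infinity and obtain Theorem~\ref{thm:degree}.
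\smallskip

\emph{Step 4) absorb the perturbation.} The trace form of the square of a Pisot number is close to a form of rank one. This lets us match the perturbation exactly with the arithmetic of $\Q(\lambda+\lambda^{-1})$. Theorem~\ref{thm:fried} then reduces to a linear equation for one multitwist, which we solve in \S\ref{sec:fried}.

\section{A linear criterion}\label{sec:criterion}

For the rest of the paper, fix $N$ and $\cC$, and a pseudo-Anosov class $h\in N$ with differential $q_0\in\cC$.

\subsection{Coordinates near a Teichm\"uller disc}
Let $H$ be the anti-invariant part of the real first cohomology of the orientation cover of $q_0$, relative to the preimages of the zeros and punctures. It has a rational structure and an alternating form $\langle\cdot,\cdot\rangle$. The quotient $\overline H$ of $H$ by the radical of this form has dimension $2n$. The real and imaginary parts $(x,y)\in H\times H$ of the periods are local coordinates on the stratum of marked differentials. We normalise the form so that the area is $\langle x,y\rangle$.

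Let $(x_0,y_0)$ be the periods of $q_0$ and let $V$ be their span, so that $H=V\oplus V^\perp$. Fix a norm on $H$ and a small $\varepsilon>0$. Let $\cU$ be the set of planes that are graphs of linear maps $u\colon V\to V^\perp$ of norm less than $\varepsilon$. Such a plane determines the differential with periods $(x_0+ux_0,y_0+uy_0)$. Each nonzero vector $z$ in the plane determines a directional measured foliation $F(z)$ of this differential.

A deformation inside a stratum that fixes the cohomology class of a directional foliation does not change its class as a measured foliation~\cite{HM,Ve1}. The maps $u$ whose graph contains $z$ form a convex set, so $F(z)$ depends only on $z$. The map $F$ is continuous and satisfies $F(tz)=|t|F(z)$. If $y,z$ span a plane in $\cU$, then $F(y)$ and $F(z)$ are the two foliations of a differential in $\cC$, and
\begin{equation}\label{eq:int}
i(F(y),F(z))=|\langle y,z\rangle|.
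\end{equation}

The class $h$ induces an automorphism $A$ of $H$. We may assume that $Ay_0=\lambda(h)y_0$ and $Ax_0=\lambda(h)^{-1}x_0$. The eigenvalues of $A$ on $V^\perp$ have modulus strictly between $\lambda(h)^{-1}$ and $\lambda(h)$, see~\cite{Fr,Mc}. If $z$ makes a sufficiently small angle with $V$, then
\begin{equation}\label{eq:equiv}
F(Az)=hF(z).
\end{equation}

Choose narrow closed convex cones $\cA$ and $\cB$ around $y_0$ and $x_0$, such that any nonzero $y\in\cA$ and $z\in\cB$ span a plane in $\cU$. Then $\langle y,z\rangle$ has constant sign, and its modulus is comparable to $|y||z|$. Choose smaller closed convex cones $\cA'$ and $\cB'$, with $y_0\in\operatorname{int}\cA'$ and $\cA'\setminus\{0\}\subset\operatorname{int}\cA$, and likewise for $x_0$ and $\cB'$.

\subsection{Multitwists}
A \emph{multicurve in $\cA'$} is a tuple $\alpha=(\alpha_1,\dots,\alpha_r)$ of pairwise orthogonal nonzero rational vectors in $\cA'$, for which there are disjoint and pairwise nonisotopic essential simple closed curves $c_j$ with
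\begin{equation}\label{eq:multi}
F\Big(\sum t_j\alpha_j\Big)=\sum t_jc_j\qquad\text{for all nonzero }t\in\R_{\ge0}^r.
\end{equation}
Multicurves in $\cB'$ are defined in the same way. For $a\in\Z^r$ we put
\[
T_\alpha^a=\prod_jT_{c_j}^{a_j}\in\Mod(\Sigma),\qquad
\tau_\alpha^a(z)=z+\sum_ja_j\langle\alpha_j,z\rangle\alpha_j .
\]
For a single vector $v$ we similarly write $\tau_v^m(z)=z+m\langle v,z\rangle v$. We call $a$ \emph{one-signed} if $a\ne0$ and either $a\ge0$ or $a\le0$.

\begin{lem}\label{lem:twist}
Let $\alpha$ be a multicurve in $\cA'$ and let $a$ be one-signed. For the appropriate convention on the handedness of twists,
\[
T_\alpha^aF(z)=F(\tau_\alpha^az)\qquad\text{for all nonzero }z\in\cB.
\]
There is a constant $R_0$, depending only on the cones, such that if all $|\alpha_j|\ge R_0$, then $\tau_\alpha^a$ maps $\cB$ into $\cA$ or into $-\cA$ and at least doubles norms on $\cB$. The same statements hold with the cones exchanged.
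\end{lem}

\begin{proof}
Put $y=\sum a_j\langle\alpha_j,z\rangle\alpha_j$. Its coefficients have one sign, so $\pm y\in\cA'$. Consider the differential with horizontal foliation $F(y)$ and vertical foliation $F(z)$. By~\eqref{eq:multi} and~\eqref{eq:int}, it has a horizontal cylinder of height $|a_j\langle\alpha_j,z\rangle|$ and circumference $|\langle\alpha_j,z\rangle|$ for each $a_j\ne0$. The moduli are the numbers $|a_j|$. Therefore $T_\alpha^a$ is represented by the affine unit shear, which takes $F(z)$ to $F(z+y)$.

Since $\cA'$ is narrow, $|y|\ge c\min_j|\alpha_j|^2|z|$ for a constant $c>0$. This gives the second assertion.
\end{proof}

We call a multicurve \emph{long} if all its components have norm at least $R_0$.

\begin{thm}\label{thm:criterion}
Let $\gamma$ and $\beta$ be long multicurves in $\cA'$ and $\cB'$, and let $a_1,b_1,\dots,a_l,b_l$ be one-signed. Then
\[
f=T_\gamma^{a_1}T_\beta^{b_1}\cdots T_\gamma^{a_l}T_\beta^{b_l}
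\]
is pseudo-Anosov and belongs to $\cC$. Its stretch factor is the spectral radius of $M=\tau_\gamma^{a_1}\tau_\beta^{b_1}\cdots\tau_\gamma^{a_l}\tau_\beta^{b_l}$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:twist}, one of $\pm M$ maps $\cA$ into itself and expands it. The Perron--Frobenius theorem for cones gives an eigenvector $y\in\cA$ whose eigenvalue is the spectral radius $\rho>1$. Thus $fF(y)=\rho F(y)$. In the same way, there is $x\in\cB$ with $f^{-1}F(x)=\rho'F(x)$. Invariance of the intersection number gives $\rho'=\rho$. Finally, $F(x)$ and $F(y)$ are the foliations of a differential in $\cC$.
\end{proof}

\section{Two multicurves in the same orbit}\label{sec:pair}

We need the following standard fact.

\begin{lem}\label{lem:dense}
Let a set of vectors span a symplectic space, and suppose that the graph joining its nonorthogonal pairs is connected. Then the transvections along these vectors generate a Zariski dense subgroup of the symplectic group.
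\end{lem}

\begin{proof}
Consider the Zariski closed set of vectors $v$ such that all $\tau_v^t$ lie in the Zariski closure of the group. Together with two nonorthogonal vectors it contains their span, because their transvections generate $\SL_2$ of that plane. Adding generic multiples of the given vectors one at a time, in an order adapted to the graph, we see that this set is the whole space.
\end{proof}

\begin{prop}\label{prop:pair}
There are long multicurves $\gamma$ in $\cA'$ and $\beta$ in $\cB'$, with $n$ components each, such that an element of $N$ maps the curves of $\gamma$ to those of $\beta$. They can be chosen so that the matrix $W=(\langle\beta_j,\gamma_l\rangle)$ avoids any given algebraic hypersurface in the space of $n\times n$ matrices.
\end{prop}

\begin{proof}
Let $\mathcal O$ be a small neighbourhood of $x_0+y_0$. By the bounds on the eigenvalues of $A$, we may assume that all $A^k\mathcal O$, $k\in\Z$, lie in the range of~\eqref{eq:equiv}. We may also assume that each $y\in\mathcal O$ spans a plane in $\cU$ with $x_0$, and also with $y_0$.

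If $y\in\mathcal O$ is rational, then $F(y)$ decomposes into cylinders, and $y=\sum t_j\alpha_j$. Here $t_j>0$ are the heights and $\alpha_j\in H$ are the classes dual to the core curves $c_j$. These classes are rational and pairwise orthogonal. By continuity, they do not depend on the plane of $\cU$ through $y$. The numbers $\langle\alpha_j,x_0\rangle$ are circumferences, up to a common sign, and so are the numbers $\langle\alpha_j,y_0\rangle$. Hence each $\alpha_j$ has positive components along $x_0$ and $y_0$. As $k\to\infty$, the vectors $A^k\alpha_j$ and $A^{-k}\alpha_j$ therefore become arbitrarily long, and their directions tend to those of $y_0$ and $x_0$, respectively.

For large $k$, the tuples $A^k\alpha$ and $A^{-k}\alpha$ are multicurves in $\cA'$ and $\cB'$, with curves $h^{\pm k}c_j$. Indeed, \eqref{eq:multi} holds for the original heights by~\eqref{eq:equiv}. Varying the heights gives a path in the stratum whose planes stay in $\cU$. By uniqueness of lifts in period coordinates, \eqref{eq:multi} holds for all $t>0$, and then for all nonzero $t\ge0$ by continuity.

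We claim that for some rational $y\in\mathcal O$, the $\alpha_j$ span a Lagrangian subspace of $\overline H$. We follow an argument of Wright~\cite{Wr}. Choose $y$ with the largest possible number of cylinders, and let $\eta$ be a small rational vector orthogonal to all $\alpha_j$. The cylinders persist in $F(y+\eta)$, and by maximality there are no others. So $\eta$ lies in the span of the $\alpha_j$, which proves the claim.

Choose finitely many rational vectors in $\mathcal O$ that span $H$, including the vector just found, and fix one large $k$. We obtain pairs $(v_i,v_i')=(A^k\alpha_i,A^{-k}\alpha_i)$, where $\alpha_i$ now runs over the cylinders of all these vectors. The $v_i$ span $H$. The curves of $v_i$ and $v_i'$ differ by $h^{2k}\in N$, so $T_{v_i'}^mT_{v_i}^{-m}\in N$ for all $m\ne0$. If $k$ is large enough, the corresponding maps $\tau_{v_i'}^m\tau_{v_i}^{-m}$ send $\cB$ into $\pm\cB'$.

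Let $\mathcal S$ be the semigroup generated by these linear maps. Its Zariski closure in $\Sp(\overline H)$ is a group. For fixed $i$ and varying $m$, the maps are hyperbolic on the plane spanned by $v_i$ and $v_i'$, and both eigenlines vary with $m$. So the closure contains $\SL_2$ of this plane. Since $\langle v_i,v_j'\rangle\ne0$ for all $i,j$, Lemma~\ref{lem:dense} shows that $\mathcal S$ is Zariski dense in $\Sp(\overline H)$.

Finally, let $\alpha$ consist of $n$ cylinders of the distinguished vector that are independent in $\overline H$. Put $\gamma=A^k\alpha$ and $\beta=\pm MA^{-k}\alpha$ with $M\in\mathcal S$. By Lemma~\ref{lem:twist}, $\beta$ is a long multicurve in $\cB'$, and its curves are the images of those of $\gamma$ under an element of $N$. As $M$ ranges over $\Sp(\overline H)$, every invertible matrix $W$ occurs. So $M\in\mathcal S$ can be chosen to avoid the hypersurface.
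\end{proof}

From now on we fix such $\beta$ and $\gamma$. The entries of $W$ are nonzero integers of the same sign. We require that all minors of $W$ are nonzero. For each $r$ with $r(r+1)/2\le n$ we also require that
\begin{equation}\label{eq:span}
\text{the matrices }w_lw_l^\top\text{ span the symmetric $r\times r$ matrices,}
\end{equation}
where $w_l\in\Z^r$ consists of the first $r$ entries of the $l$-th column of $W$.

In $\Mod(\Sigma)/N$, the twists along the curves of $\beta$ agree with those along the curves of $\gamma$, so all of them commute. Call a word in these twists \emph{balanced} if the exponent sum of each of the $2n$ curves is zero. Then \emph{every balanced word lies in $N$}.

\section{Degrees and Galois conjugates}\label{sec:degree}

In this section we keep only the first $d$ components of $\beta$ and $\gamma$. They span Lagrangian subspaces $B$ and $\Gamma$ of the symplectic space $E=B\oplus\Gamma$. Their transvections act trivially on $E^\perp$, so we can work in $E$.

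\subsection{Calculating the polynomial}
If $\langle v,w\rangle\ne0$, then both $v^\perp/v$ and $w^\perp/w$ are canonically identified with $v^\perp\cap w^\perp$, and hence with each other. Let $v_1,\dots,v_l\in E$ and $g_1,\dots,g_l\in\Sp(E)$, with indices modulo $l$, and assume that
\[
\kappa=\prod_i\langle v_i,g_iv_{i+1}\rangle\ne0 .
\]
Following $g_i$ by the canonical identification gives a map $v_{i+1}^\perp/v_{i+1}\to v_i^\perp/v_i$. Let $\Hol\in\Sp(v_1^\perp/v_1)$ be the composition of these maps. Its characteristic polynomial depends continuously on the lines $\R v_i$.

\begin{lem}\label{lem:poly}
Let $M=\tau_{v_1}^{m_1}g_1\cdots\tau_{v_l}^{m_l}g_l$. As all $|m_i|$ tend to infinity,
\[
\frac{\det(t-M)}{m_1\cdots m_l}\longrightarrow-\kappa\,t\det(t-\Hol).
\]
In particular, $2d-2$ eigenvalues of $M$ converge to those of $\Hol$, one tends to zero, and one is asymptotic to $\kappa m_1\cdots m_l$.
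\end{lem}

\begin{proof}
On $\bigwedge^jE$, the map $\tau_v^m$ acts as $1+mN_v$, where $N_v$ is contraction with $\langle v,\cdot\rangle$ followed by the exterior product with $v$. The image of $N_v$ lies in $v\wedge\bigwedge^{j-1}v^\perp\cong\bigwedge^{j-1}(v^\perp/v)$. For $\eta\in\bigwedge^{j-1}(v^\perp\cap w^\perp)$ we have $N_v(w\wedge\eta)=\langle v,w\rangle\,v\wedge\eta$. Hence the trace of $\bigwedge^jM$ has degree at most one in each $m_i$, and its coefficient of $m_1\cdots m_l$ is $\kappa$ times the trace of $\bigwedge^{j-1}\Hol$. Summing over $j$ gives the lemma.
\end{proof}

\subsection{Prescribing the limit}
Let $B^+$ and $\Gamma^+$ be the cones of strictly positive combinations of the $\beta_j$ and of the $\gamma_j$. A \emph{chain} is a finite sequence of quadruples
\[
(y_i,\delta_i,x_i,a_i)\in\Gamma^+\times\Z^d\times B^+\times\Z^d .
\]
Its \emph{holonomy} is the map $\Hol$ for the vectors $y_1,x_1,y_2,x_2,\dots$ and the maps $\tau_\gamma^{\delta_1},\tau_\beta^{a_1},\tau_\gamma^{\delta_2},\tau_\beta^{a_2},\dots$. It is defined because $\tau_\gamma^\delta$ fixes $\Gamma$ and $\tau_\beta^a$ fixes $B$. A chain is \emph{balanced} if $\sum\delta_i=\sum a_i=0$.

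Fix $y\in\Gamma^+$ and consider only chains with $y_1=y$. Concatenating such chains multiplies their holonomies.

\begin{lem}\label{lem:hol}
For every integer $p\ge1$, each element of $\Sp(y^\perp/y)$ is the holonomy of a balanced chain in which all $\delta_i$ and $a_i$ are divisible by $p$.
\end{lem}

\begin{proof}
We may assume $d\ge2$. These holonomies form a semigroup $\mathcal H$. Fix $x\in B^+$ and identify $y^\perp/y$ with $B_0\oplus\Gamma_0$, where $B_0=B\cap y^\perp$ and $\Gamma_0=\Gamma\cap x^\perp$.

Let $x'=x+\zeta$ and $y'=y+\eta$ with small $\zeta\in B_0$ and $\eta\in\Gamma_0$. The holonomy of the chain $(y,0,x',0),(y',0,x,0)$ preserves $B_0$ and $\Gamma_0$, and acts on $\Gamma_0$ by
\[
z\longmapsto z-\frac{\langle\zeta,z\rangle}{\langle x',y'\rangle}\,\eta .
\]
These are all small perturbations of the identity of rank at most one. They generate $\GL^+(\Gamma_0)$ as a semigroup, so $\mathcal H$ contains this group, acting dually on $B_0$.

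The chain $(y,\pm pe_1,x,0)$ has holonomy $\tau_v^{\pm p}$, where $v\in\Gamma_0$ is the nonzero image of $\gamma_1$. Let $g\in\GL^+(\Gamma_0)$ be multiplication by $c>0$. Then
\[
g\tau_v^{\pm p}g^{-1}\tau_v^{\mp p}=\tau_v^{\pm p(c^2-1)}
\]
comes from a balanced chain. So $\mathcal H$ contains $\tau_v^t$ for all real $t$, and by conjugation all transvections along vectors of $\Gamma_0$. The chains $(y,0,x,\pm pe_1)$ give the same for $B_0$. These transvections generate the symplectic group.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:degree}}
We obtain irreducibility by reduction modulo a prime, as in Rivin's work~\cite{Ri}. The transvections along the $\beta_j$ and $\gamma_j$ preserve the lattice spanned by these vectors. By Lemma~\ref{lem:dense} they generate a Zariski dense subgroup of $\Sp(E)$. By strong approximation~\cite{MVW}, it surjects onto $\Sp_{2d}(\mathbb F_p)$ for every large prime $p$. Fix such a prime. The group $\Sp_{2d}(\mathbb F_p)$ is perfect, and it contains an element with irreducible characteristic polynomial, namely multiplication by an element of order $p^d+1$ in $\mathbb F_{p^{2d}}$. So there is a balanced word $\prod\tau_\gamma^{\delta_i}\tau_\beta^{a_i}$ whose characteristic polynomial is irreducible modulo $p$. Turn it into a chain by choosing any vectors $y_i$ and $x_i$ with $y_1=y$.

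Let $P$ be the given polynomial of degree $d-1$, taken monic. The palindromic polynomial $t^{d-1}P(t+t^{-1})$ is the characteristic polynomial of a real symplectic matrix. By Lemma~\ref{lem:hol}, we can extend our chain to a balanced chain with
\[
\det(t-\Hol)=t^{d-1}P(t+t^{-1}),
\]
without changing $\prod\tau_\gamma^{\delta_i}\tau_\beta^{a_i}$ modulo $p$. We may assume that the chain has at least three terms.

Choose integer vectors $D_i,D_i'$ with large positive entries such that the lines through $\tilde y_i=\tau_\gamma^{D_i}\beta_1$ and $\tilde x_i=\tau_\beta^{D_i'}\gamma_1$ are close to those through $y_i$ and $x_i$. Put
\[
f=\prod_i\Big(T_\gamma^{D_i}\,T_{\beta_1}^{m_i}\,T_\gamma^{\delta_i-D_i}\Big)
\Big(T_\beta^{D_i'}\,T_{\gamma_1}^{m_i'}\,T_\beta^{a_i-D_i'}\Big),
\]
where $m_i,m_i'$ are multiples of $p$ of large modulus with $\sum m_i=\sum m_i'=0$. This word is balanced, so $f\in N$. Its factors alternate between $\gamma$ and $\beta$ and are one-signed, so Theorem~\ref{thm:criterion} applies. The corresponding linear map is
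\[
M=\prod_i\tau_{\tilde y_i}^{m_i}\,\tau_\gamma^{\delta_i}\,\tau_{\tilde x_i}^{m_i'}\,\tau_\beta^{a_i}.
\]
Since there are at least three terms, we can choose the signs so that $\kappa\prod m_im_i'>0$. By Lemma~\ref{lem:poly}, $\lambda(f)$ is then an eigenvalue of $M$. The eigenvalues other than $\lambda(f)^{\pm1}$ are as close as we like to the roots of $t^{d-1}P(t+t^{-1})$. Finally, $M\equiv\prod\tau_\gamma^{\delta_i}\tau_\beta^{a_i}$ modulo $p$. So the characteristic polynomial of $M$ is irreducible and palindromic of degree $2d$. \qed

\section{Bi-Perron units}\label{sec:fried}

In this section we prove Theorem~\ref{thm:fried}. Put $K=\Q(\lambda+\lambda^{-1})\subset\R$ and $r=6d+6$. The hypothesis says that $r(r+1)/2\le n$. We keep all components of $\gamma$ and the first $r$ components of $\beta$. We index the latter by $\{0\}\sqcup J'\sqcup J''$, where $|J'|=2d+1$ and $|J''|=4d+4$. For $w\in\Q^r$, we write $w'$ and $w''$ for its projections to $\Q^{J'}$ and $\Q^{J''}$.

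\subsection{The word}
To a vector $z=\sum x_j\beta_j+\sum t_l\gamma_l$ associate the pair $(x,w)\in\R^r\oplus\R^r$, where $w_j=\langle\beta_j,z\rangle$. This map is onto. Our transvections act trivially on its kernel, and on the quotient of $H$ by the span of the $\beta_j$ and $\gamma_l$. So we can compute spectral radii in $\R^r\oplus\R^r$. There the form is $\langle(x,w),(\tilde x,\tilde w)\rangle=x\cdot\tilde w-w\cdot\tilde x$, and
\[
\tau_\beta^a(x,w)=(x+\mathrm{diag}(a)w,\,w),\qquad
\tau_\gamma^D(x,w)=(x,\,w-S_Dx),
\]
where $S_D=\sum_lD_lw_lw_l^\top$. By~\eqref{eq:span}, the matrices $S_D$ with $D\in\Z^n$ form a lattice $\Lambda$ of full rank in the symmetric matrices. We identify symmetric matrices with bilinear forms. Put $\mathbf 1=(1,\dots,1)$, $S_*=S_{\mathbf 1}$ and $u=S_*e_0$. All entries of $S_*$ and of $u$ are positive.

Let $T'$ and $T''$ be the products of the twists along the curves of $\beta$ indexed by $J'$ and by $J''$. Let $\tau'$ and $\tau''$ be the corresponding linear maps. Our mapping class will be
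\begin{equation}\label{eq:word}
f=\big(T'\,\Psi\,T'^{-1}\big)\;T_\gamma^D\;\big(T''\,\Psi^{-1}\,T''^{-1}\big)\;T_\gamma^{-D},
\qquad
\Psi=T_\gamma^{R\mathbf 1}\,T_{\beta_0}\,T_\gamma^{\Delta-R\mathbf 1},
\end{equation}
with $D>0$ and $R>\max_l|\Delta_l|$. This word is balanced, so $f\in N$. It consists of twelve alternating one-signed factors. Thus Theorem~\ref{thm:criterion} applies after a cyclic permutation. It remains to choose $\Delta$, $R$ and $D$.

\subsection{Trace forms close to rank one}
For $b\in K$, let $[b]\in K\otimes_\Q K$ be the symmetric tensor $\sum_ib\omega_i\otimes\omega_i^*$, where $(\omega_i)$ is a basis of the ring of integers $\mathcal O_K$ and $(\omega_i^*)$ is its dual for the trace form. Under a pair of embeddings $\sigma\otimes\sigma'$, it takes the value $\sigma(b)$ if $\sigma=\sigma'$ and zero otherwise. Regard $[b]$ as a map $K^*\to K$, where $K^*$ is the dual vector space, and the form $\Tr(c\,\cdot\,\cdot)$ as a map $K\to K^*$. Their composition is multiplication by $bc$.

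\begin{lem}\label{lem:pisot}
There is a sequence of pairs $(\pi,\varpi)$ of positive algebraic integers in $\Q(\lambda)$, with $\pi\to\infty$, such that
\begin{enumerate}
\item $\pi$, $\varpi^2$ and $(\lambda^k-\lambda^{-k})/\varpi$ lie in $K$, for all $k$;
\item the tensors $\delta_1=[\pi^2]-\pi\otimes\pi$ and $\delta_2=[\varpi^2]-\pi\otimes\pi$ have bounded denominators and norm $o(\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu$ run over the large powers of a Pisot number generating $\Q(\lambda)$. If $\lambda\notin K$, let $\bar\nu$ be its conjugate over $K$, and otherwise let $\bar\nu=0$. Put $\pi=\nu+\bar\nu$ and $\varpi=\nu-\bar\nu$. Then (1) holds, because the conjugation over $K$ changes the sign of both $\varpi$ and $\lambda^k-\lambda^{-k}$. The images of $\pi$ and $\varpi^2$ under all other embeddings of $K$ tend to zero, and $\varpi^2-\pi^2=-4\nu\bar\nu=o(\pi)$. Evaluating $\delta_1$ and $\delta_2$ on all pairs of embeddings gives the norm estimate. Their denominators divide the discriminant of $K$.
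\end{proof}

Put $Y=K\oplus K$ and $\widehat Y=\Q v\oplus Y$, where $v$ is a new basis vector. Define a symmetric tensor on $\widehat Y$ by
\[
G=v\otimes v+\delta,\qquad\delta=\delta_1\oplus\delta_2 .
\]
For $i=1,2$, let $\rho_i\colon\widehat Y\to K$ be the linear map that sends $v$ to $\pi$ and is the $i$-th projection on $Y$. Then
\begin{equation}\label{eq:push}
(\rho_1\otimes\rho_1)G=[\pi^2],\qquad(\rho_2\otimes\rho_2)G=[\varpi^2].
\end{equation}

\subsection{Realising the tensor}
The next choice is independent of $\pi$.

\begin{lem}\label{lem:embed}
There is a linear map $\phi=\phi'+\phi''\colon Y\to\Q^{J'}\oplus\Q^{J''}$, with $\phi'$ and $\phi''$ injective, such that for all $e,\tilde e\in Y$:
\begin{enumerate}
\item $S_*(\phi'e,\phi''\tilde e)=S_*(\phi'e,u'')=S_*(u',\phi''\tilde e)=0$;
\item $\phi'e\cdot\phi'\tilde e=\phi''e\cdot\phi''\tilde e$.
\end{enumerate}
Moreover, $u'\notin\phi'(Y)$ and $u''\notin\phi''(Y)$.
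\end{lem}

\begin{proof}
Let $\phi'$ be an isomorphism onto the hyperplane $S_*(\cdot,u'')=0$ of $\Q^{J'}$. The vectors of $\Q^{J''}$ that are $S_*$-orthogonal to $\Q^{J'}$ form a subspace of dimension at least $2d+3$. By the Hasse--Minkowski theorem, a positive definite rational form in at least four variables represents every positive rational number. Applying this to the vectors of an orthogonal basis in turn, we embed $\phi'(Y)$ isometrically in that subspace, for the standard inner products. This defines $\phi''$. The last assertion follows from $S_*(u',u'')>0$.
\end{proof}

After multiplying $\phi$ by a fixed integer, we have $(\phi\otimes\phi)\delta\in\Lambda$ along the whole sequence of Lemma~\ref{lem:pisot}. Write $(\phi\otimes\phi)\delta=S_\Delta$ with $\Delta\in\Z^n$ and $|\Delta|=o(\pi)$. Choose integers $R\to\infty$ with
\begin{equation}\label{eq:R}
\max_l|\Delta_l|<R=o(\pi).
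\end{equation}
We are free to require that $R$ is divisible by any fixed integer.

Define $Z\colon\widehat Y\to\R^r\oplus\R^r$ by $Zv=(e_0,-Ru)$ and $Ze=(0,\phi e)$ for $e\in Y$. Its image is isotropic. Since $Zv=\tau_\gamma^{R\mathbf 1}\beta_0$, the linear map of $\Psi$ is
\[
\tau_{Zv}\,\tau_\gamma^\Delta\colon\ z\longmapsto z+\sum_{i,j}G_{ij}\langle Zb_i,z\rangle Zb_j,
\]
where $G=\sum G_{ij}b_i\otimes b_j$ in a basis $(b_i)$ of $\widehat Y$. Its inverse is obtained by replacing $G$ with $-G$. Put $Z'=\tau'Z$ and $Z''=\tau_\gamma^D\tau''Z$, and define a bilinear form on $\widehat Y$ by
\[
C_D(a,b)=\langle Z'a,Z''b\rangle .
\]

\begin{lem}\label{lem:spectrum}
Let $k\ge1$ and $c_k=(\lambda^k-\lambda^{-k})/(\pi\varpi)\in K$. Suppose that $D>0$ satisfies
\begin{equation}\label{eq:target}
C_D(a,b)=-\Tr\big(c_k\,\rho_1(a)\rho_2(b)\big)\qquad\text{for all }a,b\in\widehat Y.
\end{equation}
Then the stretch factor of~\eqref{eq:word} is $\lambda^{2k}$.
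\end{lem}

\begin{proof}
Write $C=C_D$, and let $M$ be the linear map of $f$. The image of $M-1$ lies in the image of the map $(a,b)\mapsto Z'a+Z''b$. This map intertwines $M$ with
\[
\begin{pmatrix}I&GC\\0&I\end{pmatrix}\begin{pmatrix}I&0\\GC^\top&I\end{pmatrix}.
\]
On its kernel we have $Cb=0$ and $C^\top a=0$, so the matrix above acts trivially there. Hence the eigenvalues $\mu\ne1$ of $M$ are exactly the numbers for which $\mu+\mu^{-1}-2$ is a nonzero eigenvalue of $GCGC^\top$.

Substitute~\eqref{eq:target}, permute the factors cyclically and use~\eqref{eq:push}. We find that these nonzero eigenvalues are the eigenvalues of multiplication by
\[
\pi^2\varpi^2c_k^2=(\lambda^k-\lambda^{-k})^2
\]
on $K$. So the eigenvalues of $M$ other than $1$ are the conjugates of $\lambda^{2k}$ and their inverses. As $\lambda$ is bi-Perron, the spectral radius is $\lambda^{2k}$.
\end{proof}

\subsection{Solving the linear equation}
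Let $X'a$ and $X''a$ be the first coordinates of $\tau'Za$ and $\tau''Za$. Explicitly,
\[
X'v=e_0-Ru',\quad X''v=e_0-Ru'',\quad X'e=\phi'e,\quad X''e=\phi''e\quad(e\in Y).
\]
Then $C_D=C_0-\Theta(D)$, where
\[
C_0(a,b)=\langle\tau'Za,\tau''Zb\rangle,\qquad\Theta(D)(a,b)=S_D(X'a,X''b).
\]
The map $\Theta$ is linear and defined over $\Q$. It takes $\R^n$ to the space of real bilinear forms on $\widehat Y$. Let $L$ be the real bilinear form $L(a,b)=\rho_1(a)\rho_2(b)$, defined using $K\subset\R$.

\begin{lem}\label{lem:solve}
For a suitable pair $(\pi,\varpi)$ and a suitable $R$, the following hold.
\begin{enumerate}
\item $C_0\in\Theta(\Z^n)$.
\item $\Theta$ is onto, and $\Theta(D_\infty)=L$ for some real vector $D_\infty>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma~\ref{lem:embed}(2), the form $C_0$ vanishes on $Y\times Y$. Its other values are
\[
C_0(v,e)=C_0(e,v)=R\,(u''\cdot\phi''e-u'\cdot\phi'e),\qquad
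C_0(v,v)=R^2(u'\cdot u'-u''\cdot u'').
\]
Consider $S=e_0t^\top+te_0^\top+t_0e_0e_0^\top$, with $t\in\Q^{J'}\oplus\Q^{J''}$ and $t_0\in\Q$. The form $S(X'\cdot,X''\cdot)$ vanishes on $Y\times Y$. Its values at $(v,e)$, $(e,v)$ and $(v,v)$ are
\[
t''\cdot\phi''e,\qquad t'\cdot\phi'e,\qquad t_0-R\,t\cdot u .
\]
As $\phi'$ and $\phi''$ are injective, this form equals $C_0$ for some $t=Rt^*$ and $t_0=R^2t_0^*$, where $t^*$ and $t_0^*$ are rational and independent of $R$ and $\pi$. If $R$ is divisible by a suitable fixed integer, then $S\in\Lambda$.

(2) Express bilinear forms as matrices in the basis of $\widehat Y$ consisting of $-v/R$ and a fixed basis of $Y$. The vectors $X'(-v/R)$ and $X''(-v/R)$ tend to $u'$ and $u''$. So the linear maps $S\mapsto S(X'\cdot,X''\cdot)$ converge. Their limit is onto, because the sum of $\Q u'$, $\phi'(Y)$, $\Q u''$ and $\phi''(Y)$ is direct. By~\eqref{eq:span}, the maps $\Theta$ also converge to a surjective map.

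Let $E_{00}$ be the matrix whose only nonzero entry is a $1$ in the position of $(-v/R,-v/R)$. By Lemma~\ref{lem:embed}(1), $\Theta(\mathbf 1)$ tends to $S_*(u',u'')E_{00}$. On the other hand, $\rho_i(v/R)=\pi/R$ tends to infinity by~\eqref{eq:R}, while $\rho_i$ is fixed on $Y$. Therefore $(R/\pi)^2L$ tends to $E_{00}$. It follows that far enough along the sequence, $\Theta$ is onto and a positive multiple of $L$ is the image of a vector close to $\mathbf 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fried}]
Fix $\pi$, $\varpi$, $\Delta$ and $R$ as in Lemma~\ref{lem:solve}. Only $k$ varies from now on. Equation~\eqref{eq:target} reads
\[
\Theta(D)=C_0+\Tr(c_k\,\rho_1\rho_2).
\]
Since $\lambda$ is a unit, $\lambda^k-\lambda^{-k}$ is divisible by any given nonzero algebraic integer of $\Q(\lambda)$ once $k$ is sufficiently divisible. So there is $k_0$ such that the right-hand side lies in the lattice $\Theta(\Z^n)$ for all multiples $k$ of $k_0$.

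Since $\lambda$ is bi-Perron, $\sigma(c_k)/c_k\to0$ for every embedding $\sigma$ of $K$ other than the given one. Hence the right-hand side, divided by $c_k$, tends to $L$. As $\Theta$ is onto, there are real solutions of the form $c_k(D_\infty+o(1))$. The integer solutions form a translate of a full lattice in the rational subspace $\ker\Theta$. So there is an integer solution $D$ at bounded distance from each real solution. For large $k$, all its entries are positive.

By Theorem~\ref{thm:criterion} and Lemma~\ref{lem:spectrum}, the element $f\in N$ defined in~\eqref{eq:word} belongs to $\cC$ and has stretch factor $\lambda^{2k}$. This holds for all large multiples $k$ of $k_0$, which proves the theorem.
\end{proof}

\begin{thebibliography}{MVW84}

\bibitem[DGO17]{DGO}
F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017), no.~1156.

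\bibitem[Fri85]{Fr}
D.~Fried, \emph{Growth rate of surface homeomorphisms and flow equivalence}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 539--563.

\bibitem[GM91]{GM}
F.~Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. \textbf{16} (1991), 209--237.

\bibitem[HL06]{HL}
P.~Hubert and E.~Lanneau, \emph{Veech groups without parabolic elements}, Duke Math. J. \textbf{133} (2006), 335--346.

\bibitem[HM79]{HM}
J.~Hubbard and H.~Masur, \emph{Quadratic differentials and foliations}, Acta Math. \textbf{142} (1979), 221--274.

\bibitem[Iva92]{Iv}
N.~V.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem[Ken19]{Ke}
R.~Kenyon, \emph{Pseudo-Anosov mappings and toral automorphisms}, arXiv:1912.09385.

\bibitem[LL22]{LL1}
E.~Lanneau and L.~Liechti, \emph{Trace field degrees of Abelian differentials}, arXiv preprint, 2022.

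\bibitem[LL]{LL2}
E.~Lanneau and L.~Liechti, \emph{Trace field degrees in the Torelli group}, preprint. See also L.~Liechti, \emph{Geometry and arithmetic of pseudo-Anosov stretch factors}, habilitation thesis, Fribourg, 2025, Chapter~2.

\bibitem[Lon86]{Lo}
D.~D.~Long, \emph{A note on the normal subgroups of mapping class groups}, Math. Proc. Cambridge Philos. Soc. \textbf{99} (1986), 79--87.

\bibitem[LP21]{LP}
L.~Liechti and J.~Pankau, \emph{The geometry of bi-Perron numbers with real or unimodular Galois conjugates}, Int. Math. Res. Not. (2021), rnab235.

\bibitem[McM03]{Mc}
C.~T.~McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003), 857--885.

\bibitem[MVW84]{MVW}
C.~R.~Matthews, L.~N.~Vaserstein and B.~Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. (3) \textbf{48} (1984), 514--532.

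\bibitem[Pan20]{Pa}
J.~Pankau, \emph{Salem number stretch factors and totally real fields arising from Thurston's construction}, Geom. Topol. \textbf{24} (2020), 1695--1716.

\bibitem[Pen88]{Pe}
R.~C.~Penner, \emph{A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc. \textbf{310} (1988), 179--197.

\bibitem[Riv08]{Ri}
I.~Rivin, \emph{Walks on groups, counting reducible matrices, polynomials, and surface and free group automorphisms}, Duke Math. J. \textbf{142} (2008), 353--379.

\bibitem[Shi16]{Sh}
H.~Shin, \emph{Algebraic degrees of stretch factors in mapping class groups}, Algebr. Geom. Topol. \textbf{16} (2016), 1567--1584.

\bibitem[Str17a]{St1}
B.~Strenner, \emph{Algebraic degrees of pseudo-Anosov stretch factors}, Geom. Funct. Anal. \textbf{27} (2017), 1497--1539.

\bibitem[Str17b]{St2}
B.~Strenner, \emph{Galois conjugates of pseudo-Anosov stretch factors are dense in the complex plane}, arXiv:1702.05424.

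\bibitem[Thu88]{Th}
W.~P.~Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. \textbf{19} (1988), 417--431.

\bibitem[Vee86]{Ve1}
W.~A.~Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. (2) \textbf{124} (1986), 441--530.

\bibitem[Vee89]{Ve2}
W.~A.~Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989), 553--583.

\bibitem[Wri15]{Wr}
A.~Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. \textbf{19} (2015), 413--438.

\end{thebibliography}
\end{document}
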